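\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Lat}{\mathbb L}
\newcommand{\Hp}{\mathbb H}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\lr}{\leftrightarrow}

\title{The planar Potts model with $q>4$ on non-integrable lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the random-cluster and Potts models on doubly periodic planar graphs with the symmetries of the square or of the regular hexagon. We prove that the phase transition is discontinuous for every $q>4$, on every such graph and for all symmetric couplings. This includes the kagome lattice, whose critical point is not known. No integrability is used. Instead, reflection positivity in two non-perpendicular mirrors forces a height function to be harmonic at large scales. For $q>4$, this is incompatible with the nesting of loops that a continuous transition would produce.
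\end{abstract}

\section{Introduction}

\paragraph{Phase transition of the random-cluster model on planar lattices.}
Let $G$ be a connected graph embedded in the plane with polygonal edges, so that every bounded set meets finitely many edges. Each edge carries a coupling constant $J_e>0$. Fix $q\ge1$ and $\beta>0$. The random-cluster measure on a finite subgraph $H$ with boundary condition $\xi$ is
\[
\phi^\xi_H(\omega)\ \propto\ q^{k(\omega,\xi)}\prod_{e\in\omega}v_e,\qquad v_e:=e^{\beta J_e}-1,
\]
where $\omega$ is the set of open edges and $k(\omega,\xi)$ is the number of clusters once the boundary vertices are wired according to $\xi$. Free and wired boundary conditions give two infinite-volume measures $\phi^0_\beta\le\phi^1_\beta$. On a doubly periodic graph, an infinite cluster appears at a critical point $\beta_c\in(0,\infty)$. For integer $q$, this is the critical point of the $q$-state Potts model.

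Baxter \cite{Bax} predicted from exact computations that the transition is continuous for $q\le4$ and discontinuous for $q>4$. The threshold $q=4$ is expected to be the same on all planar lattices; see \cite{Wu}. This paper establishes the discontinuity on the following class.

\begin{definition}[Symmetric lattice]
The weighted graph $G$ is a {\bf symmetric lattice} if it is invariant under two independent translations, and under the reflections in the two coordinate axes and in a third line through the origin.
\end{definition}

In other words, the symmetry group of $G$ is $p4m$ or $p6m$. Examples are the kagome lattice, the Archimedean lattices $(4,8^2)$, $(3,12^2)$, $(3,4,6,4)$ and $(4,6,12)$, and their duals. The unit cell may be arbitrarily complicated, and edges that are not related by a symmetry may have unrelated couplings.

\paragraph{Statements of the results.}

\begin{theorem}\label{t.main}
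Let $G$ be a symmetric lattice and let $q>4$. Then $\phi^1_{\beta_c}$ almost surely has an infinite cluster, while for some $c,C>0$,
\[
\phi^0_{\beta_c}(u\lr v)\le Ce^{-c|u-v|}\qquad\text{for all vertices }u,v.
\]
\end{theorem}

In particular, for integer $q\ge5$, the magnetization and the energy of the Potts model jump at $\beta_c$. Moreover, in any monotone coupling of the measures $\phi^1_\beta$, a positive expected fraction of the edges opens exactly at $\beta_c$.

The proof rests on crossing estimates. Write $B(z,r)$ for a Euclidean ball, and set $A(z,r,R):=B(z,R)\setminus B(z,r)$.

\begin{definition}[RSW property]
The model has the {\bf RSW property} if there are $c,r_0>0$ such that the following holds for every annulus $A=A(z,r,2r)$ with $r\ge r_0$ and every boundary condition $\xi$. With $\phi^\xi_A$-probability at least $c$, there is an open circuit in $A$ surrounding $z$, and the same is true for dual circuits.
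\end{definition}

Theorem~\ref{t.main} is the combination of the next two statements, of which the first is the main one.

\begin{theorem}\label{t.noRSW}
On a symmetric lattice with $q>4$, the RSW property fails for every $\beta$.
\end{theorem}

\begin{theorem}\label{t.dich}
On a symmetric lattice with $q\ge1$, either the RSW property holds at $\beta_c$, or the conclusion of Theorem~\ref{t.main} holds.
\end{theorem}

Some cases of these results are known. On $\Z^2$, continuity for $q\le4$ was proved in \cite{DST} and discontinuity for $q>4$ in \cite{DGHMT}. Ray and Spinka \cite{RS} gave a short proof of the latter. Duminil-Copin, Li and Manolescu \cite{DLM} extended both results to isoradial graphs, which include the triangular and hexagonal lattices. All these proofs need the special weights of an integrable model. For other lattices, to our knowledge, discontinuity was accessible only for sufficiently large $q$, by the methods of \cite{KS,LMMRS}.

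For square symmetry and constant couplings, Theorem~\ref{t.dich} is due to Duminil-Copin and Tassion \cite{DT}. Since we also need hexagonal symmetry, we give a full proof in Section~\ref{s.dich}. It follows their strategy, with an oblique mirror in place of the quarter turn.

\paragraph{A harmonic observable without integrability.}
Our plan has a parallel in the work of Duminil-Copin, Garban and Pete \cite{DGP} on the near-critical FK-Ising model. They weight the loop representation by its winding, at parameters where the resulting observable is no longer holomorphic. They use the fact that it still solves a Laplace-type equation, and they extract crossing information from its behavior near a flat boundary.

In our setting the lattice, rather than the temperature, is moved away from the integrable case. For $q>4$ the winding weight is real, and it defines the height function $h$ of Baxter, Kelland and Wu \cite{BKW}. The height goes up on entering a loop more often than it goes down. The RSW property would therefore make $h$ grow like the logarithm of the distance to a long open path. This drift is also the starting point of \cite{RS}, where it contradicts the symmetry $h\mapsto-h$ of the six-vertex model.

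On a general lattice there is no such symmetry, and no exact local equation. We show instead that $h$ is {\bf harmonic on average over scales}, which also forbids the drift. The source of harmonicity is reflection positivity \cite{FILS}. Each mirror imposes a sign on the fourth angular Fourier coefficient of the covariance of $h$, and two non-perpendicular mirrors impose incompatible signs. A related step appears in the work of Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} on the six-vertex model. There, harmonicity is deduced from a spectral representation and from rotation invariance, the latter being obtained by integrability.

\section{Proof of Theorem~\ref{t.noRSW}}\label{s.noRSW}

\subsection{Basic properties}

We use the FKG inequality, the domain Markov property, the comparison between boundary conditions, finite energy and planar duality; see \cite{Gri}. The dual model is a random-cluster model with the same $q$. Changing the wiring of $k$ boundary vertices changes probabilities by a factor of at most $q^k$. For a region $U$, we write $\phi^\xi_U$ for the measure on the edges that meet the interior of $U$. Constants $c,C>0$ may change from line to line.

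A {\bf mirror} is a line whose reflection preserves the weighted graph. Let $\Lat$ be the lattice of translations that preserve it.

We may assume that {\em mirrors meet $G$ only at vertices}. Indeed, an edge with an interior point on a mirror is preserved by the reflection, so it either lies along the mirror or crosses it once.
\begin{itemize}
\item Replace each edge lying along a mirror by two parallel edges, one on each side, with weight $w$ given by $v_e=2w+w^2$.
\item Then replace each edge crossing a mirror by two edges in series, with weight $w$ given by $v_e=w^2/(2w+q)$.
\end{itemize}
These operations preserve the symmetries and the law of the connections between the original vertices. The new weights, still denoted by $v_e$, are continuous and increasing in $\beta$. The dual lattice can be drawn with the same property.

\subsection{The loop representation and the height observable}

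Draw a small disc around every vertex and a thin ribbon along every open edge, respecting the symmetries. The ribbons are thin enough to avoid the mirrors outside the discs. The boundary components of the union are the {\bf loops} of $\omega$. When all clusters are finite, they are disjoint Jordan curves, and they avoid $\Lat$.

Let $q\ge4$, and write $\sqrt q=e^\lambda+e^{-\lambda}$ with $\lambda\ge0$. Given $\omega$, attach to each loop $\ell$ an independent sign $\epsilon_\ell$, equal to $\pm1$ with probability $e^{\pm\lambda}/\sqrt q$. Its mean
\[
m:=\tanh\lambda
\]
is positive exactly when $q>4$. The {\bf height function} is defined, up to an additive constant, by
\[
h(x)-h(y):=\sum_\ell\epsilon_\ell\big(1_{\ell\text{ surrounds }x}-1_{\ell\text{ surrounds }y}\big).
\]
For fixed $x,y$, this is a bounded random variable. We write $\E$ for the expectation over $\omega\sim\phi^0_\beta$ and the signs.

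Let $\theta$ be the reflection in a mirror, and let $\Hp$ be one of the two open half-planes bounded by this mirror. For bounded functions $F,F'$ of finitely many edges in $\overline\Hp$ and finitely many height differences in $\Hp$, set
\[
\langle F,F'\rangle:=\E\big[F(\omega,h)\,F'(\theta\omega,h\circ\theta)\big].
\]

\begin{proposition}[Reflection positivity]\label{p.RP}
If $q\ge4$ and $\phi^0_\beta$ has no infinite cluster, then the form $\langle\cdot,\cdot\rangle$ is symmetric and positive semidefinite.
\end{proposition}

\begin{proof}
Consider first a large ball centered on the mirror, with free boundary conditions. By Euler's formula, the number of loops is $2k(\omega)+|\omega|$ up to a constant. The weight of a configuration with signs is therefore proportional to
\[
\prod_{e\in\omega}\frac{v_e}{\sqrt q}\ \prod_\ell e^{\lambda\epsilon_\ell}.
\]
Orient each loop so that the higher side is on its left. Its total winding is then $2\pi\epsilon_\ell$, so the second product equals $\exp(\frac\lambda{2\pi}\times\text{total winding of all loops})$.

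The loops meet the mirror in a deterministic set, made of two points on the boundary of each disc centered on the mirror. Let $\eta$ record the directions in which these points are crossed. Given $\eta$, the oriented configurations in the two half-planes can be chosen independently. The weight factorizes, because winding is additive. Reflecting a half-plane configuration and reversing all orientations preserves both $\eta$ and the winding, and it turns $h$ into $h\circ\theta$. Hence
\[
\langle F,F'\rangle=\E\big[\E(F\mid\eta)\,\E(F'\mid\eta)\big],
\]
which proves the claim in the ball.

Now let the ball grow. Since the clusters of $\phi^0_\beta$ are finite, the joint law of the signed loops that meet a given bounded set converges. The claim passes to the limit.
\end{proof}

\subsection{Consequences of the RSW property}

{\bf In the rest of this section, $q>4$ and the RSW property is assumed to hold}. We look for a contradiction. Rescale the plane so that faces have diameter less than $10^{-4}$ and $r_0\le10^{-3}$.

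Applying the RSW property in disjoint annuli shows that an open or dual path crosses $A(z,r,R)$ with probability at most $C(r/R)^c$, uniformly in the boundary condition. So there is a unique infinite-volume measure $\phi$. It is invariant under the symmetries of $G$, and its clusters are finite.

\begin{lemma}\label{l.basic}
Let $z\in\R^2$ and $R\ge r\ge1/2$.
\begin{itemize}
\item[(a)] The probability that some loop crosses $A(z,r,R)$ is at most $C(r/R)^c$.
\item[(b)] If an event $E$ depends on the edges meeting $B(z,r)$, and an event $W$ depends on the edges not meeting $B(z,R)$, then $|\phi(E\mid W)-\phi(E)|\le C(r/R)^c$.
\item[(c)] Let $L(z,r)$ be the number of loops of diameter at least $r$ that meet $B(z,50r)$. Then $\phi[L(z,r)^4\mid W]\le C$ for every non-empty increasing event $W$ depending on finitely many edges. The constant does not depend on $W$.
\end{itemize}
\end{lemma}

\begin{proof}
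Part (a) follows from the bound on open paths.

For (b), couple an arbitrary boundary condition on $B(z,R)$ monotonically with the wired one, revealing the boundary cluster of the wired configuration first. If this cluster does not reach the edges meeting $B(z,r)$, the two configurations have the same conditional law on these edges.

For (c), put $s=r/100$ and cover $B(z,50r)$ by a bounded number of balls $B(x,s)$. It is enough to control the number of loops that cross one annulus $A(x,s,20s)$. Choose one crossing arc on each of these loops. The arcs cut the annulus into sectors. No dual path crosses an arc, and each arc has a dual path running along one of its sides. So there are at most $2Y$ arcs, where $Y$ is the number of dual clusters of the configuration restricted to $A:=A(x,2s,16s)$ that cross $A$.

Explore these clusters one at a time. The edges of $A$ bordering an explored dual cluster are open. By the FKG inequality, conditioning on $W$ can only decrease the dual configuration. At each stage, the unexplored dual configuration is therefore dominated by the dual model on $A$ with its whole boundary wired. By the RSW property, that model has no crossing with probability at least $c/q$. Thus $Y$ has a uniform exponential tail.
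\end{proof}

We shall also use Ibragimov's inequality \cite{Ibr}. If $|\phi(E\mid W)-\phi(E)|\le\delta$ for all $E\in\sigma(X)$ and $W\in\sigma(X')$, then $|\Cov(X,X')|\le2\sqrt\delta\,\|X\|_2\|X'\|_2$.

For $z\in\Lat$ and $j\ge1$, let $N_j(z)$ be the number of loops surrounding $z$ with diameter in $(2^{j-1},2^j]$. Let $N_0(z)$ count those with diameter at most $1$. Let $H_j(z)$ be the sum of the signs of the loops counted by $N_j(z)$. The variable $N_j(z)$ depends only on the edges meeting $B(z,2^{j+1})$. Its fourth moment is uniformly bounded by Lemma~\ref{l.basic}(c).

Set $n_k:=\sum_{j\le k}\phi[N_j(0)]$. With probability at least $c$, there is an open circuit in $A(0,r,2r)$ and a dual circuit in $A(0,4r,8r)$, and then a loop separates them. Hence, for all $k,l\ge0$,
\begin{equation}\label{e.nest}
cl-C\ \le\ n_{k+l}-n_k\ \le\ Cl.
\end{equation}

Our main object is the function
\[
V(z):=\tfrac12\,\E\big[(h(z)-h(0))^2\big],\qquad z\in\Lat.
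\]

\begin{proposition}\label{p.reg}
If $R\ge1$ and $z,z'\in\Lat$ satisfy $R\le|z|,|z'|\le4R$, then
\[
|V(z)-V(z')|\le C\Big(\frac{1+|z-z'|}R\Big)^c.
\]
\end{proposition}

\begin{proof}
Let $K_{ij}(z):=\Cov(H_i(0),H_j(z))$. Conditioning on $\omega$ shows that $K_{ij}(z)=m^2\Cov(N_i(0),N_j(z))$, unless $i=j$ and $|z|\le2^j$. We claim that
\begin{align}
|K_{ij}(z)|&\le C\,2^{-c|i-j|},\label{e.K1}\\
|K_{ij}(z)|&\le C\,\big(2^{\max(i,j)}/|z|\big)^c,\label{e.K2}\\
\|H_j(z)-H_j(z')\|_2&\le C\,\big((1+|z-z'|)/2^j\big)^c.\label{e.K3}
\end{align}
Since the moments are bounded, each estimate needs a proof only when its right-hand side is small.

For \eqref{e.K1}, suppose by symmetry that $i<j$, and put $\rho=2^{(i+j)/2}$. Write $N_j(z)=N'+N''$, where $N'$ counts the loops that avoid $B(0,2\rho)$. By Lemma~\ref{l.basic}(a) and H\"older's inequality, $\|N''\|_2\le C(\rho/2^j)^c$. By Lemma~\ref{l.basic}(b) and Ibragimov's inequality, $|\Cov(N_i(0),N')|\le C(2^i/\rho)^c$.

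The bound \eqref{e.K2} follows directly from Lemma~\ref{l.basic}(b) and Ibragimov's inequality. For \eqref{e.K3}, the difference vanishes unless a loop of diameter larger than $2^{j-1}$ meets the segment $[z,z']$, so Lemma~\ref{l.basic}(a) and H\"older's inequality apply.

By \eqref{e.K3}, the series $h(z)-h(0)=\sum_j(H_j(z)-H_j(0))$ converges in $L^2$. Its terms are centered, so
\[
V(z)=\lim_{k\to\infty}\sum_{i,j\le k}\big(K_{ij}(0)-K_{ij}(z)\big).
\]
Put $\delta=(1+|z-z'|)/R$ and $u_j=2^j/R$. The three estimates give
\begin{align*}
|K_{ij}(z)-K_{ij}(z')|&\le C\min\big\{2^{-|i-j|},\ 2^{|i-j|}u_j,\ \delta/u_j\big\}^c\\
&\le C\,2^{-c|i-j|/2}\min\{u_j,\delta/u_j\}^{c/4}.
\end{align*}
The sum over $i$ and $j$ is at most $C\delta^{c/8}$.
\end{proof}

\subsection{Harmonicity on average over scales}

Let $[x]$ denote a point of $\Lat$ nearest to $x$. Let $\mu$ be a finite signed measure of total mass zero, with compact support in $\Hp$. For large $R$, set
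\[
h_R(\mu):=\int h([Rx])\,\mu(dx).
\]

\begin{proposition}\label{p.harm}
Let $\Hp$ be the upper half-plane. If $\int f\,d\mu=0$ for every function $f$ that is harmonic in $\Hp$, then
\[
\liminf_{R\to\infty}\ \langle h_R(\mu),h_R(\mu)\rangle=0.
\]
\end{proposition}

\begin{proof}
{\em Step 1: a scale-invariant limit.} Fix a unit vector $e$. For $x\ne0$, define
\[
V_R(x):=V([Rx])-V([Re]),\qquad \Gamma_M(x):=\frac1{\log M}\int_1^MV_R(x)\,\frac{dR}R.
\]
By Proposition~\ref{p.reg}, we have $|V_R(x)|\le C(1+|\log|x||)$. On compact subsets of $\R^2\setminus\{0\}$, we also have $|V_R(x)-V_R(x')|\le C(|x-x'|+1/R)^c$. So along some sequence $M\to\infty$, the functions $\Gamma_M$ converge locally uniformly to a continuous function $\Gamma$.

Averaging the identity $V_R(tx)=V_{tR}(x)+V_R(te)$ gives $\Gamma(tx)=\Gamma(x)+\Gamma(te)$ for $t>0$. Therefore
\[
\Gamma(x)=\kappa\log|x|+g(x/|x|)
\]
for some $\kappa\in\R$ and some continuous function $g$. This function is invariant under $x\mapsto-x$ and under the reflections in the mirrors through $0$.

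Let $\theta$ be any of these reflections, and let $\nu$ be a signed measure of mass zero with compact support on one side of its mirror. Then
\[
\langle h_R(\nu),h_R(\nu)\rangle=-\iint V([Rx]-\theta[Ry])\,\nu(dx)\nu(dy).
\]
By Proposition~\ref{p.reg}, this equals $-\iint V_R(x-\theta y)\,\nu(dx)\nu(dy)+O(R^{-c})$. Its logarithmic average over $R\le M$ thus converges, along our sequence, to
\begin{equation}\label{e.Q}
Q(\nu):=-\iint\Gamma(x-\theta y)\,\nu(dx)\nu(dy).
\end{equation}
Proposition~\ref{p.RP} gives $Q(\nu)\ge0$.

\medskip
{\em Step 2: the constraint imposed by one mirror.} Choose coordinates in which the mirror is horizontal, and let $\varphi$ be the angle measured from the vertical. By its symmetries, $g$ has a Fourier series of the form $\sum_{n\ge0}g_n\cos2n\varphi$. Put
\[
\Psi(r):=\sum_{n\ge0}g_nr^n,\qquad |r|<1.
\]
Let $P_s(u)=s/(\pi(s^2+u^2))$ be the Poisson kernel. At the point $(u,t)$ with $t>0$, we have $e^{2i\varphi}=(t+iu)/(t-iu)$. This is a bounded holomorphic function of $u$ in the upper half-plane. Apply the Poisson formula to its powers and to $\log|t-iu|$, and approximate $g$ uniformly by its Fej\'er sums. We obtain
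\begin{equation}\label{e.poisson}
\int_\R\Gamma(u,t)\,P_s(u)\,du=\kappa\log(s+t)+\Psi\Big(\frac{t-s}{t+s}\Big).
\end{equation}

For $|a|<1/2$, let $\nu_a$ be the probability measure with density $P_{1/2-a}$ on the horizontal line at height $1/2+a$. Since $P_s*P_{s'}=P_{s+s'}$, formula \eqref{e.poisson} gives
\[
\iint\Gamma(x-\theta y)\,\nu_a(dx)\nu_b(dy)=\kappa\log2+\Psi(a+b).
\]
The inequality $Q\ge0$ extends to combinations of the $\nu_a$ of mass zero, by truncation and dominated convergence. Hence $-\sum_{i,j}c_ic_j\Psi(a_i+a_j)\ge0$ whenever $\sum_i c_i=0$. Taking difference quotients at $0$ and at $b$, we find that the matrix
\[
-\begin{pmatrix}\Psi''(0)&\Psi''(b)\\ \Psi''(b)&\Psi''(2b)\end{pmatrix}
\]
is positive semidefinite for $|b|<1/2$. Since $\Psi''(0)=2g_2$, we conclude that
\begin{equation}\label{e.sign}
g_2\le0,\qquad\text{and if }g_2=0,\text{ then }g_n=0\text{ for all }n\ge2.
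\end{equation}\medskip
{\em Step 3: two mirrors.} Apply \eqref{e.sign} to the horizontal axis and to the third mirror. They make an angle $\vartheta\notin\frac\pi2\Z$. The number $I:=\int g\,e^{4i\varphi}d\varphi$ is real and nonpositive in the first frame. In the second frame it becomes $e^{\pm4i\vartheta}I$, which is also real and nonpositive. As $e^{4i\vartheta}\ne1$, we get $I=0$.

By \eqref{e.sign}, $g=g_0+g_1\cos2\varphi$. Invariance under the third reflection forces $g_1=0$. Thus $\Gamma(x)=\kappa\log|x|+g_0$.

For $y\in\Hp$, the function $x\mapsto\Gamma(x-\theta y)$ is now harmonic in $\Hp$, so $Q(\mu)=0$. The nonnegative numbers $\langle h_R(\mu),h_R(\mu)\rangle$ therefore have logarithmic averages tending to $0$ along a sequence. The proposition follows.
\end{proof}

\subsection{The height near a flat wall}

\begin{proof}[Proof of Theorem~\ref{t.noRSW}]
Let $T$ be a large constant, to be chosen below. Consider the rectangle $D=(-T^2,T^2)\times(1,T^2)$ and the point $x_0=(0,T)$. Let $\nu$ be the harmonic measure on $\partial D$ seen from $x_0$, and put $\mu:=\delta_{x_0}-\nu$. Proposition~\ref{p.harm} applies to $\mu$. The measure $\nu$ gives mass at least $1-C/T$ to the bottom side of $D$.

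Let $W$ be the event that $[-2T^2R,2T^2R]\times[-2R,-R]$ is crossed horizontally by an open path. A chain of overlapping circuits produces such a path. By the RSW property and the FKG inequality,
\begin{equation}\label{e.wall}
\phi(W)\ge c(T)>0\qquad\text{for all large }R.
\end{equation}
On $W$, select one crossing $\gamma$. The height is constant along $\gamma$, and we denote its value by $h(\gamma)$.

Take $x\in\overline D$ and $z=[Rx]$. Let $y\ge R/2$ be the vertical coordinate of $z$, and let $k=k(x)$ be the largest integer with $2^k\le y/4$. A loop of diameter at most $2^k$ cannot surround $\gamma$. A loop that surrounds exactly one of $z$ and $\gamma$ must meet the vertical segment from $z$ down to height $-2R$. This segment has length less than $40\cdot2^k$. Hence, on $W$,
\[
\Big|h(z)-h(\gamma)-\sum_{j\le k}H_j(z)\Big|\le L(z,2^k).
\]
Given $W$, the right-hand side has bounded expectation, by Lemma~\ref{l.basic}(c).

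The event $W$ does not depend on the edges meeting $B(z,y)$. For $j\le k$, Lemma~\ref{l.basic}(b) shows that the laws of $N_j(z)$ under $\phi$ and under $\phi(\cdot\mid W)$ are within $C(2^j/y)^c$ in total variation. Both laws have bounded second moments. So their means differ by at most $C(2^j/y)^{c/2}$. Summing over $j\le k$,
\[
\E\big[h(z)-h(\gamma)\,\big|\,W\big]=m\,n_{k(x)}+O(1),
\]
where the error is uniform in $x$, $R$ and $T$.

Up to bounded errors, $k(x)$ equals $\log_2(TR)$ at $x_0$ and $\log_2R$ on the bottom of $D$, and it is at most $\log_2(T^2R)$ everywhere. Integrate against $\mu$. The term $h(\gamma)$ cancels, and \eqref{e.nest} gives
\[
\E[h_R(\mu)\mid W]\ \ge\ m\Big(c\log T-C\,\frac{\log T}T\Big)-C.
\]
Since $m>0$, we can fix $T$ so that the right-hand side is at least $1$.

The reflected event $\theta W$ depends only on edges in the upper half-plane. By \eqref{e.wall} and the Cauchy--Schwarz inequality for the form $\langle\cdot,\cdot\rangle$,
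\[
c(T)\ \le\ \E[h_R(\mu)1_W]\ =\ \langle h_R(\mu),1_{\theta W}\rangle\ \le\ \langle h_R(\mu),h_R(\mu)\rangle^{1/2}
\]
for all large $R$. This contradicts Proposition~\ref{p.harm}.
\end{proof}

\section{Proof of Theorem~\ref{t.dich}}\label{s.dich}

In this section, $q\ge1$ and $\beta=\beta_c$. The horizontal and vertical mirrors form a periodic grid, and all rectangles have their sides on this grid. All lengths are large, and are rounded so that the translations and reflections below are symmetries of $G$. Rounding affects only the constants.

Let $\sigma$ be the reflection in the third mirror. It maps the horizontal direction to a non-horizontal one, and the vertical direction to a non-vertical one. Every statement below also holds for the dual model, with wired and free boundary conditions exchanged.

We repeatedly use the following standard fact. If the lowest open crossing of a rectangle is revealed from below, then the configuration above it dominates the one obtained by wiring the bottom side. If a dual crossing is revealed instead, the configuration above it is dominated by the one with a free bottom side.

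\subsection{From short crossings to long crossings}

Let $Q$ be a finite subgraph with two boundary arcs $A,A'$. We write $\alpha(Q,A,A')$ for the probability that $A\lr A'$ in $Q$, when $A\cup A'$ is wired and the rest of the boundary is free. If the two arcs are wired separately, this probability is at least $\alpha/q$.

\begin{lemma}\label{l.three}
There is a constant $K\ge1$ with the following property. Let $\phi$ be a random-cluster measure, with any boundary condition, on a graph containing a rectangle $R$. Let $S_1,S_2,S_3$ be disjoint segments, in this order, on one side of $R$, and call another side the target. Let $\mathcal E$ be the event that each $S_i$ is connected in $R$ to the target. Let $\mathcal B$ be the event that two of the $S_i$ are connected in $R$.
\begin{itemize}
\item[(i)] Suppose that the target is opposite to the segments, at a distance at least $K$ times its length. Then $\phi(\mathcal E)\le(q+1)\phi(\mathcal B)$.
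\item[(ii)] Suppose that the segments are on the bottom, numbered from the left, and that the target is the left side. Suppose also that the vertical median of $R$ is a mirror, with $S_1$ on its left. Then $\phi(\mathcal E)\le(q+1)\phi(\mathcal B)+\phi(\mathcal E')$, where $\mathcal E'$ is the event that $S_1$ is connected to the target within the left half of $R$.
\end{itemize}
\end{lemma}

\begin{proof}
Among the open paths in $R$ from $S_1$ to the target, let $\gamma_1$ be the extremal one on the side away from $S_3$. Define $\gamma_3$ in the same way, starting from $S_3$. If the two paths meet, then $\mathcal B$ occurs.

Otherwise, condition on $\gamma_1$, $\gamma_3$ and all edges outside the region $\Omega\subset R$ between them. In $\Omega$ we then have a random-cluster measure $P$ for which each of the two paths is wired. Let $\mathcal C$ be the event that $S_2$ is connected in $R$ to the target but not to $\gamma_1\cup\gamma_3$. Since $\mathcal E\setminus\mathcal B\subset\mathcal C$, it is enough to find $\alpha$ such that
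\begin{equation}\label{e.alpha}
P(\mathcal C)\le\alpha\qquad\text{and}\qquad P(\gamma_1\lr\gamma_3\text{ in }\Omega)\ge\alpha/q.
\end{equation}
In case (ii), we need this only when $\gamma_1$ meets the median, since otherwise $\mathcal E'$ occurs. We use two comparisons.

{\em Upper bound.} Reveal the clusters of $\gamma_1$ and $\gamma_3$ in $R$. The remaining part $U$ of $\Omega$ is attached to the rest of the graph only along the target and along the side containing the segments. The event $\mathcal C$ requires a path in $U$ between these two sides.

{\em Lower bound.} Suppose that the part of a graph $Q$ outside $\Omega$ splits into two disjoint pieces. Suppose that one contains $A$ and touches $\Omega$ only along $\gamma_1$, and that the other contains $A'$ and touches $\Omega$ only along $\gamma_3$. Take the measure on $Q$ with $A$ and $A'$ wired separately, and condition both pieces to be open. This raises the probability of $A\lr A'$, and it induces on $Q\cap\Omega$ less wiring than $P$ does. Hence $P(\gamma_1\lr\gamma_3\text{ in }\Omega)\ge\alpha(Q,A,A')/q$.

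In case (i), let $\alpha$ be the quantity associated with $R$ and its two short sides. The upper bound gives $P(\mathcal C)\le\alpha$. If $K$ is large, some translate $Q$ of $\sigma R$ passes across $R$, avoiding the short sides of $R$, with one end beyond each long side. The lower bound applies to $Q$ and its two ends. By symmetry, it involves the same $\alpha$.

In case (ii), let $\theta$ be the reflection in the median, and let $A$ be the part of $\gamma_1$ after its last visit to the median. Let $Q$ be the part of $R$ on or above the simple curve $A\cup\theta A$. Let $A'$ consist of the right side of $Q$ and the right half of the top. Set
\[
\alpha:=\alpha(Q,A,A')=\alpha(Q,\theta A,\theta A').
\]
The arc $A'$ lies on or beyond $\gamma_3$, so the lower bound applies to $(Q,A,A')$. On the other hand, a path in $U$ from the bottom to the target avoids $A$. After its last visit to $\theta A$, it therefore crosses $Q$ from $\theta A$ to $\theta A'$. The graph $U\cap Q$ is attached to the rest only along these two arcs, so $P(\mathcal C)\le\alpha$.
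\end{proof}

Fix a height $H$, and put $w=H/(50K)$ and $I_j=[jw,(j+1)w]\times\{0\}$. We define two events.
\begin{itemize}
\item $\mathcal V$: the segment $I_0$ is connected, inside $[-20w,21w]\times[0,H]$, to the top, left or right side of this rectangle.
\item $\mathcal D$: an open path in $[-30w,30w]\times[0,H]$ joins $(-\infty,0]\times\{0\}$ to $[w,\infty)\times\{0\}$.
\end{itemize}
Any vertical crossing of the band $\R\times[0,H]$ realizes a translate of $\mathcal V$. If the translates of $\mathcal D$ by $0,\frac w2,w,\dots,k\frac w2$ all occur, then $[0,kw/2]\times[0,H]$ is crossed horizontally. Indeed, two paths in the band with interlaced endpoints must meet.

A {\bf strip measure} is a random-cluster measure on an infinite horizontal strip, each of whose two sides is wired or free. It is invariant under horizontal translations and under the reflections in vertical mirrors.

\begin{lemma}\label{l.bridge}
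If $\phi$ is a strip measure whose strip contains $\R\times[0,H]$, then $\phi(\mathcal D)\ge c\,\phi(\mathcal V)^6$. Moreover, $\phi^1_{B(0,r)}(\mathcal D)\ge c\,\phi^1_{B(0,4r)}(\mathcal V)^6$ for all $r\ge2H$.
\end{lemma}

\begin{proof}
In the second case, let $\phi$ be the wired measure on the ball of radius $2r$ centered at $(-w/2,0)$. In both cases, $\phi$ is invariant under the reflection in the line $x=-w/2$.

Let $3v$ be the probability of $\mathcal V$ that appears in the statement. Split $\mathcal V$ according to the side that is reached, and use symmetry and monotonicity in the domain. We find a side, either the top or the left one, such that the corresponding event and its translates by $2w$ and $4w$ each have $\phi$-probability at least $v$. By the FKG inequality, all three occur with probability at least $v^3$.

Let $\mathcal B'$ be the event that two of $I_{-2},I_0,I_2,I_4$ are connected in $[-20w,25w]\times[0,H]$. If the side is the top, Lemma~\ref{l.three}(i) in this rectangle gives $v^3\le(q+1)\phi(\mathcal B')$.

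If it is the left side, apply Lemma~\ref{l.three}(ii) to $I_0,I_2,I_4$ in $[-16w,25w]\times[0,H]$. The event $\mathcal E'$ and its reflection in $x=-w/2$ provide two paths in $[-16w,15w]\times[0,H]$. One goes from $I_0$ to the left side and the other from $I_{-2}$ to the right side, so they meet. Thus $\phi(\mathcal E')^2\le\phi(\mathcal B')$, and $v^3\le(q+2)\phi(\mathcal B')^{1/2}$.

Finally, $\mathcal B'$ implies one of three translates of $\mathcal D$. We conclude by translation invariance, or by monotonicity in the domain.
\end{proof}

\subsection{Crossings with favorable boundary conditions}

\begin{lemma}\label{l.volume}
For all large $n$ and all $N\ge n$, with $\phi^1_{[0,N]^2}$-probability at least $\exp(-CN^2/n^2)$, every band $[0,N]\times[jn,(j+1)n]$ in the square is crossed horizontally by an open path.
\end{lemma}

\begin{proof}
There is $\varepsilon>0$ such that, for all large $r$,
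\begin{equation}\label{e.crit}
\phi^1_{B(0,2r)}\big(\text{an open path crosses }A(0,r,2r)\big)\ge\varepsilon.
\end{equation}
Otherwise, the reverse strict inequality would persist for some $\beta>\beta_c$, and for small $\varepsilon$ a Peierls argument would exclude an infinite cluster there. The dual statement holds for a similar reason. If it failed, dual connections would decay exponentially at some $\beta<\beta_c$, and there would be an infinite cluster at that $\beta$.

Take $r=4\rho H$ in \eqref{e.crit}, with $\rho$ a large constant. Where the crossing meets the circle of radius $3r/2$, it contains a subpath of diameter $O(H)$ that crosses a horizontal band of height $H$, or the image of such a band under $\sigma$. It therefore realizes one of $O(\rho)$ images of $\mathcal V$ under symmetries of $G$. By a union bound and monotonicity in the domain, $\phi^1_{B(0,\rho H)}(\mathcal V)\ge c(\rho)$. By Lemma~\ref{l.bridge}, the same is true for $\mathcal D$.

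Let $\mathcal O(z,s)$ be the event that an open circuit in $A(z,s,2s)$ surrounds $z$. Such a circuit can be built from a bounded number of images of $\mathcal D$ under translations and $\sigma$, with $H$ a small multiple of $s$. By the FKG inequality, for every $\rho\ge2$ and all large $s$,
\begin{equation}\label{e.circ}
\phi^1_{B(z,\rho s)}(\mathcal O(z,s))\ge c(\rho).
\end{equation}

Now let $s$ decrease through the values $4^in/10$, from a value of order $N$ down to $n/10$. At each scale, impose the events $\mathcal O(z,s)$ one at a time, for all $z\in\frac s2\Z^2$ within distance $4s$ of the square. We work under the wired measure on a ball of radius $CN$, which is dominated on the square by $\phi^1_{[0,N]^2}$.

The first scale has probability at least $c$, by \eqref{e.circ}. At every later scale, the preceding one provides an open circuit that surrounds $B(z,2s)$ and lies in $B(z,10s)$. Reveal the outermost such circuit in the relevant annulus. All the events imposed so far are increasing, so \eqref{e.circ} and the FKG inequality show that $\mathcal O(z,s)$ has conditional probability at least $c$.

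There are $O(N^2/n^2)$ events in total, and the circuits of the last scale cross every band.
\end{proof}

\subsection{The cost of a crossing in a strip}

Under a strip measure, a band of length $N$ is crossed horizontally with probability $e^{-\kappa N+o(N)}$ for some $\kappa\in[0,\infty)$. We call $\kappa$ the {\bf cost} of the crossing. The limit exists because the probability is submultiplicative when the two ends of the strip are wired. The boundary conditions at the ends change it only by a factor independent of $N$.

\begin{lemma}\label{l.push}
In a strip of height $n$ with one free side and one wired side, an open crossing of the band of height $n/10$ along the free side has cost at most $C/n$.
\end{lemma}

\begin{proof}
Let $\phi$ be the measure on $\R\times[0,6n]$ with free bottom and wired top. Let $\kappa$ and $\kappa^*$ be the costs of an open and of a dual crossing of the band $\R\times[3n,4n]$. It is enough to show that $\kappa\le C/n$. Indeed, revealing the highest crossing then moves the wired side from height $6n$ to height $4n$, and a bounded number of such steps proves the lemma.

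\medskip
{\em Step 1: $\min(\kappa,\kappa^*)\le C/n$.} Cut $R=[0,Kn]\times[3n,4n]$ into five horizontal slices of equal height, and put $v=1/(2q+6)$. Suppose that some slice is crossed vertically by an open path with probability at least $v$. Then a union bound, Lemma~\ref{l.bridge} and the FKG inequality give $\kappa\le C/n$. The same argument for dual paths gives $\kappa^*\le C/n$.

If neither case occurs, the first, third and fifth slices are all crossed horizontally by open paths with probability at least $1-3v$. The left sides of two of these slices are connected in $R$ with probability at most $2v$. This contradicts Lemma~\ref{l.three}(i).

\medskip
{\em Step 2: $\kappa\le\kappa^*+C/n$.} Work under $\phi^1_{[0,N]^2}$, and consider the bands $B_j=[0,N]\times[3jn,(3j+1)n]$ for $0\le j\le k$, where $k\sim N/(3n)$. Let $E_j$ be the event that $B_0,\dots,B_j$ have dual horizontal crossings and $B_{j+1},\dots,B_k$ have open ones. Let $F_j$ be the same event with no requirement on $B_{j+1}$.

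On $F_j$, reveal the lowest dual crossing of $B_j$, everything below it, and everything above height $(3j+6)n$. Up to the boundary conditions at the ends, the remaining configuration is dominated by a translate of $\phi$. Hence the probabilities in the square satisfy
\[
\Pr(E_j)\le e^{-\kappa N+o(N)}\Pr(F_j),\qquad \Pr(E_{j+1})\ge e^{-\kappa^*N+o(N)}\Pr(F_j).
\]
Multiplying over $0\le j\le k-2$ gives $\Pr(E_0)\le\exp(-(\kappa-\kappa^*)kN+o(N^2))$. On the other hand, Lemma~\ref{l.volume} and finite energy give $\Pr(E_0)\ge\exp(-CN^2/n^2-O(N))$. Letting $N\to\infty$ completes the proof.
\end{proof}

Let $a(n)$ be the cost of an open crossing of a strip of height $n$ with two free sides. Let $b(n)$ be the cost of a dual crossing of a strip of height $n$ with two wired sides. Both are nonincreasing in $n$, and we denote their limits by $a_\infty$ and $b_\infty$.

\begin{lemma}\label{l.costs}
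We have $a(n)\le a_\infty+C/n$ and $a_\infty\le2b_\infty$. The same holds with $a$ and $b$ exchanged.
\end{lemma}

\begin{proof}
Consider the strip $\R\times[0,2n]$ with free sides. An open crossing of its lower half costs at most $a(n)$. Reveal the lowest one. By Lemma~\ref{l.push}, an open crossing of the top band of height $n/5$ costs at most $C/n$ more.

Keep only this last event, and reveal the top band. By the dual of Lemma~\ref{l.push}, a dual crossing within distance $n/5$ below this band costs at most $C/n$ more. Given the lowest such dual crossing, the open crossing of the top band costs at least $a(n/2)$. Therefore
\[
a(n/2)\le a(n)+C/n.
\]
Summing over dyadic scales gives the first claim.

Next, cut $[0,N]^2$ into bands of height $n$, and use wired boundary conditions. Ask for open crossings of the even bands and dual crossings of the odd bands. By Lemma~\ref{l.volume} and the definition of $b$, this has probability at least
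\[
\exp\big(-CN^2/n^2-b(n)N^2/(2n)-o(N^2)\big).
\]
The event involves about $N/(4n)$ disjoint triples of bands in which an open crossing lies between two dual ones. So its probability is at most $\exp(-a(3n)N^2/(4n)+o(N^2))$. Hence $a(3n)\le2b(n)+C/n$, which gives the second claim.
\end{proof}

\subsection{Proofs of Theorems~\ref{t.dich} and~\ref{t.main}}

\begin{proof}[Proof of Theorem~\ref{t.dich}]
By Lemma~\ref{l.costs}, either $a_\infty$ and $b_\infty$ are both positive, or both $a(n)$ and $b(n)$ are at most $C/n$.

\medskip
{\em First case: $a_\infty,b_\infty>0$.} Let $u,v$ be vertices whose horizontal coordinates differ by a large amount $s$. Choose a ball $B$ such that $\phi^0_B(u\lr v)\ge\frac12\phi^0_{\beta_c}(u\lr v)$. Reflect this connection repeatedly in the vertical mirrors nearest to its endpoints, and join consecutive copies by open paths of bounded length.

By the FKG inequality, a sufficiently wide free strip is then crossed at a cost of at most $-\log(c\,\phi^0_{\beta_c}(u\lr v))/(s-C)$. This cost is at least $a_\infty$, so
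\[
\phi^0_{\beta_c}(u\lr v)\le Ce^{-a_\infty s}.
\]
Applying $\sigma$ if necessary, we get exponential decay in $|u-v|$ in all directions.

In the same way, dual connections decay exponentially under $\phi^1_{\beta_c}$. By the Borel--Cantelli lemma, a large ball is surrounded by no dual circuit with probability close to $1$. So $\phi^1_{\beta_c}$ almost surely has an infinite cluster.

\medskip
{\em Second case: $a(n),b(n)\le C/n$.} Let $\alpha$ be the quantity associated with $R=[0,K'n]\times[0,n]$ and its two short sides, where $K'$ is a large constant. A translate of $\sigma R$ passes across a horizontal strip of height $n$, with one end beyond each side. We can place disjoint such translates at spacing $Cn$.

If the sides of the strip are wired, each translate contains an open vertical crossing of the strip with conditional probability at least $\alpha$. This is the lower bound from the proof of Lemma~\ref{l.three}, with the two ends wired together. Thus
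\[
b(n)\ge\frac cn\log\frac1{1-\alpha},\qquad\text{and so}\qquad 1-\alpha\ge c.
\]

Now divide the free strip of height $n$ into rectangles of length $\rho n$, separated by gaps of length $K'n$. Since $a(n)\le C/n$, the first $k$ rectangles are all crossed horizontally with probability at least $c(\rho)^k$, for large $k$. Given this event, each gap has a vertical dual crossing with conditional probability at least $1-\alpha$.

For every second rectangle, reveal from the outside the dual crossings of the two adjacent gaps. The configuration between them is dominated by the free measure on a rectangle of length $(\rho+2K')n$. Taking $k$-th roots, we obtain
\[
\phi^0_{[-K'n,(\rho+K')n]\times[0,n]}\big([0,\rho n]\times[0,n]\text{ is crossed horizontally}\big)\ge c(\rho).
\]
Take $\rho$ large and $n$ a small multiple of $r$. A bounded number of images of this event under translations and $\sigma$ then forms an open circuit in $A(z,r,2r)$, and the corresponding free rectangles fit in the annulus. By the FKG inequality, such a circuit has probability at least $c$ under every boundary condition. The same argument applies to dual circuits, so the RSW property holds.
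\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
For $q>4$, Theorem~\ref{t.noRSW} excludes the first alternative of Theorem~\ref{t.dich}.
\end{proof}

\section{What about lattices with fewer mirrors?}

Section~\ref{s.noRSW} uses only two mirrors that are neither parallel nor perpendicular. Two perpendicular mirrors would not suffice for our argument, since they impose the same sign in \eqref{e.sign}. Without any mirror, Proposition~\ref{p.RP} is not available at all. We therefore do not settle the following question.

\begin{question}
Is the transition discontinuous for all $q>4$ on every doubly periodic planar graph?
\end{question}

The proof also gives no explicit bound on the correlation length of $\phi^0_{\beta_c}$. On $\Z^2$, its logarithm is of order $1/\sqrt{q-4}$ as $q\searrow4$ \cite{DGHMT}.

\begin{question}
Does the same rate hold on every symmetric lattice?
\end{question}

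\small
\begin{thebibliography}{DGHMT21}

\bibitem[Bax73]{Bax} R.~J. Baxter. Potts model at the critical temperature. {\em J. Phys. C} 6, 1973.

\bibitem[BKW76]{BKW} R.~J. Baxter, S.~B. Kelland and F.~Y. Wu. Equivalence of the Potts model or Whitney polynomial with an ice-type model. {\em J. Phys. A} 9, 1976.

\bibitem[DGHMT21]{DGHMT} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu and V. Tassion. Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 54, 2021.

\bibitem[DGP14]{DGP} H. Duminil-Copin, C. Garban and G. Pete. The near-critical planar FK-Ising model. {\em Comm. Math. Phys.} 326, 2014.

\bibitem[DKLM26]{DKLM} H. Duminil-Copin, K.~K. Kozlowski, P. Lammers and I. Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-1/2$. Preprint, 2026.

\bibitem[DLM18]{DLM} H. Duminil-Copin, J.-H. Li and I. Manolescu. Universality for the random-cluster model on isoradial graphs. {\em Electron. J. Probab.} 23, 2018.

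\bibitem[DST17]{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. {\em Comm. Math. Phys.} 349, 2017.

\bibitem[DT20]{DT} H. Duminil-Copin and V. Tassion. Renormalization of crossing probabilities in the planar random-cluster model. {\em Mosc. Math. J.} 20, 2020.

\bibitem[FILS78]{FILS} J. Fr\"ohlich, R. Israel, E.~H. Lieb and B. Simon. Phase transitions and reflection positivity I. {\em Comm. Math. Phys.} 62, 1978.

\bibitem[Gri06]{Gri} G. Grimmett. {\em The Random-Cluster Model}. Springer, 2006.

\bibitem[Ibr62]{Ibr} I.~A. Ibragimov. Some limit theorems for stationary processes. {\em Theory Probab. Appl.} 7, 1962.

\bibitem[KS82]{KS} R. Koteck\'y and S.~B. Shlosman. First-order phase transitions in large entropy lattice models. {\em Comm. Math. Phys.} 83, 1982.

\bibitem[LMMRS91]{LMMRS} L. Laanait, A. Messager, S. Miracle-Sol\'e, J. Ruiz and S. Shlosman. Interfaces in the Potts model I: Pirogov--Sinai theory of the Fortuin--Kasteleyn representation. {\em Comm. Math. Phys.} 140, 1991.

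\bibitem[RS20]{RS} G. Ray and Y. Spinka. A short proof of the discontinuity of phase transition in the planar random-cluster model with $q>4$. {\em Comm. Math. Phys.} 378, 2020.

\bibitem[Wu82]{Wu} F.~Y. Wu. The Potts model. {\em Rev. Mod. Phys.} 54, 1982.

\end{thebibliography}

\end{document}
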